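\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\calF}{\mathcal F}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Xns}{X_{\mathrm{ns}}^+}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Integral points on modular curves in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
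\subjclass[2020]{Primary 11G18; Secondary 11Y16, 11Y50, 11G16}

\begin{abstract}
Let $S$ be a fixed finite set of primes. Let $X_G$ be a modular curve over $\QQ$ of level dividing $N$ that has positive genus or at least three cusps. We show that the $S$-integral points of $X_G$ can be found by a deterministic algorithm in time polynomial in $N$. Runge's condition is not needed, and neither is any unproved hypothesis. The main case is the non-split Cartan curve $\Xns(p)$. We apply lattice reduction to Taylor expansions, of order about $p/4$, of logarithms of Siegel units. The class number and the fundamental units of the $p$-th cyclotomic field are never computed.
\end{abstract}

\maketitle

\section{Introduction}

Let $N>2$ be an integer and let $G$ be a subgroup of $\GL_2(\ZZ/N\ZZ)$ with $-I\in G$ and $\det(G)=(\ZZ/N\ZZ)^\times$. The modular curve $X_G$ is then defined over $\QQ$. We write $Y_G$ for the complement of its cusps and $j$ for its map to the $j$-line. For a finite set of primes $S$, let $\ZZ_S$ be the ring of $S$-integers and define
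\[
\mathcal J(G,S):=j(Y_G(\QQ))\cap \ZZ_S .
\]
We say that $X_G$ is of \textsf{Siegel type} if it has positive genus or at least three cusps. In this case $\mathcal J(G,S)$ is finite by Siegel's theorem. This paper is about the cost of finding it.

Earlier general results bound the heights of its elements. Bilu and Parent \cite{BP} did this under Runge's condition, and Zywina \cite{Zy} improved their bound to $N^{12}\log N$. For curves with at least three cusps, Sha \cite{Sha} used Baker's method to give a bound of the form $\exp(O_S(N\log N))$. These are bounds for the logarithmic height, so even a polynomial one leaves exponentially many values of $j$ to examine. Our main result is that the points themselves can be found in polynomial time.

\begin{thm}\label{T:main}
Let $S$ be a finite set of primes. There is a deterministic algorithm that, given $N$ and $G$ as above with $X_G$ of Siegel type, computes $\mathcal J(G,S)$ in time $N^{O_S(1)}$.
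\end{thm}

The essential case is the curve $\Xns(p)$ attached to the normalizer of a non-split Cartan subgroup of $\GL_2(\FF_p)$. This is the family left over in Serre's uniformity question by \cite{Ma,Se81,BPR}. Its cusps form a single Galois orbit, so Runge's condition fails.

\begin{thm}\label{T:ns}
There is a deterministic algorithm that, given a prime $p\geq 7$, computes all integers of the form $j(P)$ with $P\in \Xns(p)(\QQ)$ in time $p^{O(1)}$.
\end{thm}

\begin{remark}\hfill
\begin{enumerate}
\item
The closest earlier work is by Bajolet, Bilu and Matschke \cite{BBM}, who showed by computation that the integral points of $\Xns(p)$ are CM points for $11\leq p\leq 97$. They identify possible integral points with lattice points on an analytic curve, cover the curve by ellipsoids, and search each ellipsoid with the Fincke--Pohst algorithm. Our curve $\alpha$ is a version of theirs. We know of no polynomial bound for the running time of their search.

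\item
The computation in \cite{BBM} starts from the bound $\log|j(P)|\leq p^{O(p)}$ of Bajolet and Sha \cite{BS}, which becomes polynomial when $(p-1)/2$ has a bounded divisor $d\geq 3$. We need a polynomial bound for every $p$, and prove one in \S\ref{S:height}.

\item
Theorem~\ref{T:ns} decides, for each given $p$, whether every integral point of $\Xns(p)$ is a CM point. We do not prove that the answer is always yes, and we prove nothing about non-integral points. Turcas \cite[\S1.4]{Tu} reports a December 2026 announcement by Alp\"oge, released without proofs, of Vojta's conjecture and of Serre's uniformity over $\QQ$ for $p>2^{2^{161}}$. If confirmed, this would make Theorem~\ref{T:ns} trivial as an asymptotic statement, but would say nothing about the primes below that threshold. We make no use of it.

\item
The algorithm of Theorem~\ref{T:ns} is explicit. We have not tried to make its exponent small and have not implemented it. The algorithm of Theorem~\ref{T:main} includes a finite table that depends only on $S$ and whose existence we take from Siegel's theorem. The table is consulted only when $X_G$ has at most two cusps.
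\end{enumerate}
\end{remark}

\subsection{Overview}

Set $n=(p-1)/2$. At an integral point of $\Xns(p)$, a suitable modular unit takes a value that is a $p$-unit of the real cyclotomic field $F$ of degree $n$. Writing this value in terms of cyclotomic numbers gives a vector of exponents in $\QQ^n$. Its denominator divides $2h$, where $h$ is the class number of $F$. We do not know $h$ and use only that $2h\leq p^p$. The vector of exponents is also the value $\alpha(y)$ of an explicit analytic function at a real number $y$, and $y$ is at most a fixed power of $p$.

We thus want the rational points of denominator at most $p^p$ on an analytic arc in $\RR^n$. There are two exponential obstacles: the number of possible denominators, and the factor $2^{O(n)}$ lost in the LLL algorithm. Both are overcome by the size of the dimension. On an interval of length $\delta$, the arc stays within about $\delta^{n/2}$ of the span of its first $n/2$ Taylor coefficients. This beats any loss of the form $p^{O(p)}$ as soon as $\delta$ is a fixed negative power of $p$. So polynomially many intervals suffice, and on each of them LLL gives an integer vector $w$ such that $w\cdot\alpha(y)=0$ at all the points we want. The function $w\cdot\alpha$ is not identically zero, because its derivative is a nonzero Eisenstein series. A quantitative form of this fact lets us compute its zeros.

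Finding relations on short arcs is the idea of Bombieri and Pila \cite{BoPi}. Lattice reduction was used to find such relations by Coppersmith \cite{Co}, and to search near curves by Elkies \cite{El}. Hanrot \cite{Ha} solved Thue equations using a subgroup of unknown index in the unit group.

In \S\S\ref{S:background}--\ref{S:main}, we deduce Theorem~\ref{T:main} from Theorem~\ref{T:ns}. The units are recalled in \S\ref{S:units} and the function $\alpha$ is studied in \S\ref{S:alpha}. We bound $y$ in \S\ref{S:height}, construct $w$ in \S\ref{S:relation}, and prove Theorem~\ref{T:ns} in \S\ref{S:final}.

\subsection{Notation}

Time is measured in bit operations, and $G$ is given by a list of its elements. Heights are absolute and logarithmic. We set $\zeta_N=e^{2\pi i/N}$ and write $D_K$ for the discriminant of a number field $K$. The Euclidean norm of a vector is $|v|$ and the operator norm of a matrix is $\|A\|$. The $q$-expansion of the modular invariant is $J(q)=q^{-1}+744+\cdots$.

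The following tasks can be done in deterministic polynomial time:
\begin{itemize}
\item reducing a basis of a lattice of rank $n$ with rational coordinates, which gives a nonzero vector at most $2^{(n-1)/2}$ times longer than the shortest one \cite{LLL};
\item factoring polynomials over number fields \cite{AKL};
\item approximating all real roots of a nonzero polynomial in $\QQ[x]$ to a given number of digits \cite[Chapter~10]{BPRoy};
\item evaluating elementary functions to a given number of digits.
\end{itemize}

\section{Background: modular curves}\label{S:background}

We follow the conventions of \cite[\S2]{Zy}. Let $\calF_N$ be the field of modular functions of level $N$ with Fourier coefficients in $\QQ(\zeta_N)$. It is a Galois extension of $\QQ(j)$, with group $\GL_2(\ZZ/N\ZZ)/\{\pm I\}$ acting on the right by $f\mapsto f*A$. Matrices of determinant $1$ act by substitution, and $\operatorname{diag}(1,d)$ acts on Fourier coefficients by $\zeta_N\mapsto\zeta_N^d$. For any subgroup $G$, the curve $X_G$ has function field $\calF_N^G$ and field of constants $K_G=\QQ(\zeta_N)^{\det G}$. When $-I\in G$, it is uniformized by the inverse image $\Gamma_G$ of $G$ in $\SL_2(\ZZ)$.

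Our algorithms first produce a list of candidates for $j(P)$. The next lemma removes the false ones.

\begin{lemma}\label{L:test}
Let $N$ and $G$ be as in the introduction and let $j_0\in\QQ$. One can decide whether $j_0\in j(Y_G(\QQ))$ in time polynomial in $N$ and the height of $j_0$.
\end{lemma}
\begin{proof}
Choose an elliptic curve $E/\QQ$ with invariant $j_0$. By the moduli interpretation \cite{DR}, the fiber of $Y_G(\Qbar)$ over $j_0$ is the Galois set
\[
G^t\backslash \Isom\big(E[N],(\ZZ/N\ZZ)^2\big)/\Aut(E_{\Qbar}),
\]
where $G^t$ is the transposed group. The field $\QQ(E[N],\zeta_{12})$ has degree at most $4N^4$. It is generated by $\zeta_{12}$ and the four coordinates of a basis of $E[N]$. Starting from the division polynomials, we can therefore construct it, and then find its automorphisms, by a bounded number of rounds of factoring over number fields. We then list the Galois set above and look for a fixed point.
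\end{proof}

We also need to know that congruence subgroups with few cusps have small level. Much more precise results in this direction are due to Bilu and Illengo \cite{BI}; the following is enough here.

\begin{lemma}\label{L:few cusps}
Let $m>1$ be squarefree. There is a power $M$ of $m$ with the following property. Let $\Gamma$ be a congruence subgroup that contains $-I$ and has level dividing a power of $m$. If $\Gamma\cdot\Gamma(M)$ has at most two cusps, then $\Gamma\supseteq\Gamma(M)$.
\end{lemma}
\begin{proof}
Suppose not, and let $\Gamma_k$ be a counterexample for $M=m^k$. Let $H_k$ be its closure in $\prod_{\ell\mid m}\SL_2(\ZZ_\ell)$ and let $U_i$ be the kernel of reduction modulo $m^i$. After passing to a subsequence, there is a closed subgroup $H$ such that, for each $i$, we have $H_kU_i=HU_i$ for all large $k$.

Cusps correspond to orbits on primitive vectors. So $H$ has at most two orbits on the primitive vectors modulo each $m^i$, and hence on those of $\prod_{\ell\mid m}\ZZ_\ell^2$. These orbits are closed, and so they are open. The orbits of the finite index subgroup $H\cap U_1$ are then open too.

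Since $U_1$ is a product of pro-$\ell$ groups, $H\cap U_1$ is a product of subgroups of the $\SL_2(\ZZ_\ell)$. The Lie algebra $\mathfrak h$ of such a factor satisfies $\mathfrak hv=\QQ_\ell^2$ for all $v\neq0$. A proper subalgebra of $\mathfrak{sl}_2(\QQ_\ell)$ has dimension at most $1$ or preserves a line, so $\mathfrak h=\mathfrak{sl}_2(\QQ_\ell)$. Thus $H\supseteq U_i$ for some $i\geq2$.

For large $k$ we now have $(H_k\cap U_i)U_{i+1}=U_i$. As $U_{i+1}$ is the Frattini subgroup of $U_i$, this gives $H_k\supseteq U_i$, which is a contradiction when $k\geq i$.
\end{proof}

\section{A fixed curve over varying fields}\label{S:fixed}

In this section we fix a positive integer $d$. For $B\geq2$, we call a number field \textsf{$B$-small} if it has degree at most $d$ and discriminant at most $B$ in absolute value. Implied constants may depend on everything except $B$.

\begin{lemma}\label{L:list units}
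Fix a finite set of primes $T$. In time $B^{O(1)}$, one can compute a list of algebraic numbers that contains every $T$-unit of height at most $B$ in every $B$-small field.
\end{lemma}
\begin{proof}
By Minkowski's theorem, a $B$-small field $K$ is generated by an algebraic integer whose conjugates are $O(B^{1/2})$. So we can list defining polynomials for all such fields. Their discriminants can be factored by trial division, and we can then compute $\OO_K$ and its primes above $T$, see \cite[\S4]{Le}.

Let $u\in K$ be a $T$-unit of height at most $B$. There are $B^{O(1)}$ possibilities for the fractional ideal $\mathfrak a=u\OO_K$ and the integers $k_\sigma=\lceil\log|\sigma u|\rceil$, where $\sigma$ runs over the complex embeddings. We keep only those with $0\leq\sum_\sigma k_\sigma-\log N\mathfrak a\leq d+1$. Embed $\mathfrak a$ as a lattice by $a\mapsto(e^{-k_\sigma}\sigma a)_\sigma$. Its nonzero vectors have length $\gg1$, since a nonzero element of $\mathfrak a$ has norm at least $N\mathfrak a$ in absolute value. The image of $u$ has length $O(1)$. So $u$ has coordinates $O(1)$ in a reduced basis, and we list all such combinations.
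\end{proof}

\begin{prop}\label{P:fixed}
Fix a finite set of primes $S$ and a modular curve $X_H$. Assume one of the following:
\begin{itemize}
\item[(a)] $X_H$ has at least three cusps;
\item[(b)] $X_H$ has positive genus and is, over $\Qbar$, a Galois cover of a modular curve of genus $0$, compatibly with $j$.
\end{itemize}
In time $B^{O(1)}$, one can compute a list of rational numbers that contains $j(Y_H(K))\cap\ZZ_S$ for every $B$-small field $K\supseteq K_H$.
\end{prop}
\begin{proof}
We will find a nonconstant algebraic function $u$ of $j$ and a finite set $T\supseteq S$, both independent of $B$, with the following property. At each point $P$ in question, $u$ has a value that is a $T$-unit of height $B^{O(1)}$ in a field of bounded degree and discriminant $B^{O(1)}$. This suffices: Lemma~\ref{L:list units}, with larger $d$ and $B$, lists these values, and we then solve for $j$ in the fixed irreducible polynomial relation between $u$ and $j$.

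In case (a), let $u$ be a nonconstant modular unit on $X_H$. For suitable $T$, both $u$ and $u^{-1}$ are integral over $\ZZ_T[j]$. Sha \cite[Theorems~1.2 and 1.3]{Sha} bounds the height of $j(P)$ by $c|D_K|^c$, where $c$ depends only on the level, $d$ and $S$. So $u(P)$ has height $B^{O(1)}$.

In case (b), we use Siegel's classical construction. Choose a coordinate $x$ on the genus $0$ curve whose pole is a cusp. Let $b_1,b_2,\ldots$ be the finite branch points of $X_H$ over the $x$-line, with ramification indices $e_1,e_2,\ldots\geq2$. By the Riemann--Hurwitz formula, we can number them so that one of the following holds.
\begin{itemize}
\item
We have $e_1=e_2=e_3=2$. Adjoin $w_i=\sqrt{x-b_i}$ for $i\leq3$, and consider the three functions $w_1-w_2$, $w_2-w_3$ and $w_3-w_1$.
\item
We have $e_1\geq2$ and $e_2\geq3$. Adjoin $z=(x-b_1)^{1/e_1}$, choose distinct $e_1$-th roots $z_1,z_2$ of $b_2-b_1$, and adjoin $w_i=(z-z_i)^{1/e_2}$ for $i\leq2$. Consider the functions $w_1-\omega w_2$ for three distinct $e_2$-th roots of unity $\omega$.
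\end{itemize}
In both cases we obtain a finite \'etale cover of $Y_H$. The three functions are units on it, because each divides a nonzero constant. They are linearly dependent and pairwise not proportional. So there is a nonconstant $u$ such that $u$ and $1-u$ are units on the cover.

By the Chevalley--Weil theorem, for suitable $T$ the point $P$ lifts to an extension $K'/K$ of bounded degree that is unramified outside $T$, and $u$ and $1-u$ take $T$-unit values there. We have $|D_{K'}|\leq B^{O(1)}$. Bugeaud and Gy\H ory \cite{BG} bound the height of a solution of this unit equation by a polynomial in the $T$-regulator of $K'$, when $T$ and the degree are fixed. That regulator is $O(|D_{K'}|)$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

We assume Theorem~\ref{T:ns}, which is proved in \S\ref{S:final}. By Lemma~\ref{L:test}, it suffices to compute a list of rational numbers that contains $\mathcal J(G,S)$. Let $m$ be the product of the primes that are at most $37$ or at most $\ell+1$ for some $\ell\in S$.

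Suppose first that $G$ does not surject onto $\GL_2(\FF_p)$ for some prime $p\mid N$ with $p\nmid m$. Let $E/\QQ$ be an elliptic curve without CM such that $j(E)\in\mathcal J(G,S)$. Its mod $p$ representation is not surjective and $p>37$. By the theorems of Mazur \cite{Ma}, Serre \cite[\S8.4]{Se81} and Bilu--Parent--Rebolledo \cite{BPR}, the image lies in the normalizer of a non-split Cartan subgroup.

If $\ell\in S$ divides the denominator of $j(E)$, then Tate's uniformization shows that a Frobenius element at $\ell$ has eigenvalues $\pm(1,\ell)$ on $E[p]$. An element of the normalizer with eigenvalues in $\FF_p$ is scalar or has trace $0$. So $\ell\equiv\pm1\pmod p$, which is impossible as $p>\ell+1$. Thus $j(E)\in\ZZ$. Our list consists of the output of Theorem~\ref{T:ns} and the thirteen rational CM invariants.

We may now assume that there is no such prime. Set $H_0=G\cap\SL_2(\ZZ/N\ZZ)$.

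\begin{lemma}
The level of $\Gamma_G$ divides a power of $m$.
\end{lemma}
\begin{proof}
Let $p\nmid m$ be a prime and suppose that $p^e$ exactly divides $N$, with $e\geq1$. The group $H_0$ contains $[G,G]$, so it surjects onto $\SL_2(\FF_p)$. By Dickson's classification, the simple group $\PSL_2(\FF_p)$ is not a subquotient of $\SL_2(\ZZ/Np^{-e}\ZZ)$. It is therefore a composition factor of the intersection of $H_0$ with the direct factor $\SL_2(\ZZ/p^e\ZZ)$. That intersection surjects onto $\PSL_2(\FF_p)$, and so it is the whole factor by \cite[IV.3.4, Lemmas~2 and 3]{Se68}.
\end{proof}

Take $M$ as in Lemma~\ref{L:few cusps}; it depends only on $S$. We may assume that $M\mid N$. Let $H$ and $G_1$ be the images of $H_0$ and $G$ modulo $M$. There are finitely many possibilities for these two groups, and $H$ is normal in $G_1$.

Let $G'$ be the group of elements of $G$ whose image modulo $M$ lies in $H$, and set $K=K_{G'}$. Since $G'\supseteq H_0$, the curve $X_{G'}$ is the base extension of $X_G$ to $K$, and $[K:\QQ]=[G:G']\leq M^4$. As $K\subseteq\QQ(\zeta_N)$, we have $|D_K|\leq N^{M^4}$. The natural map $X_{G'}\to X_H$ shows that
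\[
\mathcal J(G,S)\subseteq j(Y_H(K))\cap\ZZ_S.
\]
If $X_H$ has at least three cusps, Proposition~\ref{P:fixed}(a) gives the list.

Otherwise $\Gamma_H=\Gamma_G$ by Lemma~\ref{L:few cusps}, so $X_H$ has positive genus. If $X_{G_1}$ has genus $0$, we apply Proposition~\ref{P:fixed}(b). If $X_{G_1}$ has positive genus, then $\mathcal J(G,S)$ is contained in $\mathcal J(G_1,S)$, which is finite by Siegel's theorem. These finitely many finite sets make up the table mentioned in the introduction. \qed

\section{Background: cyclotomic units and Siegel units}\label{S:units}

For the rest of the paper, $p\geq41$ is a prime. Set
\[
\zeta=\zeta_p,\qquad F=\QQ(\zeta+\zeta^{-1}),\qquad \Delta=\FF_p^\times/\{\pm1\},\qquad n=|\Delta|=\frac{p-1}2,\qquad R=p^p.
\]
For $b\in\Delta$, let $\sigma_b$ be the corresponding automorphism of $F$. Vectors in $\CC^n$ are indexed by $\Delta$, and $\one=(1,\ldots,1)$. For a vector $v$ and a character $\chi$ of $\Delta$, set $v_\chi=\sum_c\chi(c)v_c$.

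\subsection{Cyclotomic units}

Let $h$ be the class number of $F$. For $c\in\Delta$, set $\pi_c=|1-\zeta^c|^2$ and $\ell_c=\log\pi_c$. Note that $|\ell_c|\leq2\log p$. Define the vector $\ell=(\ell_c)$ and the symmetric matrix $L=(\ell_{bc})_{b,c\in\Delta}$.

\begin{lemma}\label{L:cyclotomic}\hfill
\begin{enumerate}
\item The matrix $L$ is invertible, and $\|L\|\leq p^2$, $\|L^{-1}\|\leq R$ and $2h\leq R$.
\item For $u\in\OO_F[1/p]^\times$, the vector $L^{-1}(\log|\sigma_cu|)_c$ lies in $(2h)^{-1}\ZZ^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $L\chi=\ell_\chi\bar\chi$, so the singular values of $L$ are the numbers $|\ell_\chi|\leq2n\log p\leq p^2$. For the trivial character $\ell_\chi=\log p$. For the others, $|\ell_\chi|$ is $\sqrt p$ times the absolute value of the Dirichlet $L$-function of $\chi$ at $1$, see \cite[Theorem~4.9]{Wa}. The class number formula gives
\[
|\det L|=2^{n-1}h\operatorname{Reg}(F)\log p.
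\]
Every regulator exceeds $0.2$ by \cite{Fr}. So $2h\leq|\det L|\leq p^{2n}\leq R$, and $\|L^{-1}\|\leq\|L\|^{n-1}/|\det L|\leq R$.

For (ii), write $u$ as a power of $\pi_1$ times a unit. The cyclotomic units have index $h$ in $\OO_F^\times$ by \cite[Theorem~8.2]{Wa}, and their squares are generated by the $\pi_b/\pi_1$. So $u^{2h}=\prod_b\pi_b^{m_b}$ with $m_b\in\ZZ$. Now apply $\sigma_c$ and take logarithms.
\end{proof}

In particular, the $\pi_c$ are multiplicatively independent.

\subsection{Siegel units}

Let $t=e^{2\pi i\tau/p}$. For $r\in\FF_p$, represented by an integer with $0\leq r<p$, set $\beta(r)=6r^2-6rp+p^2$. For a nonzero row vector $a=(r,s)\in\FF_p^2$, the $12p$-th power of the Siegel function of index $a/p$ is
\[
\theta_a=\zeta^{6rs}\,t^{\beta(r)}\prod_{\substack{k\geq0\\k\equiv r}}(1-\zeta^st^k)^{12p}\prod_{\substack{k>0\\k\equiv-r}}(1-\zeta^{-s}t^k)^{12p},
\]
where the congruences are modulo $p$. It lies in $\calF_p$ and is integral over $\ZZ[j]$. Moreover,
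\begin{equation}\label{E:theta}
\theta_a*A=\theta_{aA}\quad\text{for }A\in\GL_2(\FF_p),\qquad\text{and}\qquad\prod_{a\neq0}\theta_a=\pm p^{12p};
\end{equation}
see \cite[Chapter~2]{KL} or \cite[\S3]{Sha}.

Fix a non-square $\varepsilon\in\FF_p$. We identify $(r,s)$ with $s+r\sqrt\varepsilon\in\FF_{p^2}$, whose norm is $Q(r,s)=s^2-\varepsilon r^2$. For $c\in\Delta$, define
\[
u_c:=\prod_{Q(a)=\pm c}\theta_a.
\]
There are $2(p+1)$ factors, and their index set is stable under changing the sign of $r$ or $s$. Expanding the logarithms gives, for real $t$ with $0<|t|<1$,
\begin{equation}\label{E:log u}
\log|u_c(t)|=\nu_c\log|t|+\gamma_c+\sum_{m\geq1}\frac{e_{m,c}}m\,t^m,
\end{equation}
where
\[
\nu_c=\sum_{Q(r,s)=\pm c}\beta(r),\qquad
\gamma_c=12p\sum_{b\in\Delta,\ b^2=c}\ell_b,\qquad
e_{m,c}=-24p\sum_{kl=m}k\sum_{s:\ Q(k,s)=\pm c}\zeta^{sl}.
\]
Let $\nu$, $\gamma$ and $e_m$ be the corresponding vectors and set $e_0=\nu$. Then $t\,u_c'(t)/u_c(t)=\sum_{m\geq0}e_{m,c}t^m$. The entries of $e_m$ lie in $\OO_F$. For each $k$ there are at most four values of $s$, so
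\begin{equation}\label{E:sizes}
|\nu_c|\leq p^4,\qquad|\gamma_c|\leq p^3,\qquad|\sigma_b(e_{m,c})|\leq p^3m^2\quad(m\geq1,\ b\in\Delta).
\end{equation}

\begin{lemma}\label{L:nu}
For every nontrivial character $\chi$ of $\Delta$, we have $|\nu_\chi|\geq p^3/5$.
\end{lemma}
\begin{proof}
The Fourier series of the second Bernoulli polynomial gives $\beta(r)=3p^2\pi^{-2}\sum_{k\neq0}\zeta^{kr}/k^2$. Hence
\[
\nu_\chi=\frac{3p^2}{\pi^2}\sum_{k\neq0}\frac1{k^2}\sum_{a=(r,s)\neq0}\chi(Q(a))\zeta^{kr}.
\]
The character $\chi\circ Q$ of $\FF_{p^2}^\times$ is nontrivial. So the inner sum is $0$ if $p\mid k$. Otherwise it is $\bar\chi(k^2)\mathfrak g$, where $\mathfrak g$ is a Gauss sum of $\FF_{p^2}$ and $|\mathfrak g|=p$. Therefore $|\nu_\chi|\geq6p^3\pi^{-2}(1-\sum_{k\geq2}k^{-2})\geq p^3/5$.
\end{proof}

\section{Properties of $\alpha$}\label{S:alpha}

Fix a non-square $\varepsilon\in\FF_p$ and a sign $\eta=\pm1$. For $\operatorname{Re}(y)>0$, define
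\[
x(y):=-y\nu+\gamma+\sum_{m\geq1}\frac{e_m}m(\eta e^{-y})^m\qquad\text{and}\qquad\alpha(y):=L^{-1}x(y).
\]
These functions are holomorphic. For real $y$ they are real, and $x(y)=(\log|u_c(\eta e^{-y})|)_c$ by (\ref{E:log u}). From (\ref{E:theta}) and $L\one=(\log p)\one$, we get
\begin{equation}\label{E:sum alpha}
\one\cdot\alpha(y)=12p\qquad\text{and}\qquad\one\cdot e_m=0\quad(m\geq0).
\end{equation}
From (\ref{E:sizes}), we get
\begin{equation}\label{E:x bounds}
|x(y)|\leq p^6(1+|y|)\quad\text{if }\operatorname{Re}(y)\geq4/p,\qquad|x(y)+y\nu-\gamma|\leq p^4e^{-y}\quad\text{if }y\geq1.
\end{equation}

We call a real number $y\geq5/p$ \textsf{special} for $(\varepsilon,\eta)$ if $2h\,\alpha(y)\in\ZZ^n$.

\begin{prop}\label{P:special}
Let $P\in\Xns(p)(\QQ)$ be a point for which $j(P)$ is an integer outside $[0,1728]$. Then there are $\varepsilon$, $\eta$ and a special number $y$ for $(\varepsilon,\eta)$ such that $j(P)=J(\eta e^{-py})$.
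\end{prop}
\begin{proof}
We have $j(P)=j(\tau)$ for some $\tau$ with real part $0$ or $1/2$ and imaginary part greater than $\sqrt3/2$. After translating by an integer, the real part is $0$ or $p/2$. Then $t=\eta e^{-y}$ with $y>\pi\sqrt3/p>5/p$, and $j(P)=J(t^p)=J(\eta e^{-py})$.

Evaluation at $\tau$ is a place of $\calF_p$. It is unramified over $\QQ(j)$, since $j(P)\neq0,1728$. So for each $\sigma\in\Gal(\Qbar/\QQ)$ there is a matrix $A_\sigma$, unique up to sign, such that
\[
\sigma(f(\tau))=(f*A_\sigma)(\tau)
\]
for all $f\in\calF_p$ that are holomorphic on the upper half-plane. Taking $f=\zeta$ gives $\sigma(\zeta)=\zeta^{\det A_\sigma}$. Since $t$ is real, complex conjugation corresponds to $\operatorname{diag}(1,-1)$.

Because $P$ is rational, the $A_\sigma$ all lie in the normalizer of some non-split Cartan subgroup. Hence there is an anisotropic quadratic form $Q$ with $Q(aA_\sigma)=\pm\det(A_\sigma)Q(a)$, where the sign depends only on $\sigma$. In particular $Q(r,-s)=\pm Q(r,s)$. The minus sign would make $Q$ a multiple of the isotropic form $rs$. So $Q$ is diagonal, and after scaling it equals $s^2-\varepsilon r^2$ with $\varepsilon$ a non-square.

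With this $\varepsilon$, (\ref{E:theta}) gives $\sigma(u_c(\tau))=u_{c\det A_\sigma}(\tau)$. Thus $u_1(\tau)\in F$ and $\sigma_c(u_1(\tau))=u_c(\tau)$. The $u_c(\tau)$ are algebraic integers with product $\pm p^{12p}$. So $u_1(\tau)\in\OO_F[1/p]^\times$, and Lemma~\ref{L:cyclotomic}(ii) shows that $y$ is special.
\end{proof}

The next lemma says, in a quantitative way, that (\ref{E:sum alpha}) is the only linear relation satisfied identically by $\alpha$.

\begin{lemma}\label{L:independence}
Let $v\in\RR^n$ satisfy $v\cdot\one=0$. Then $|v\cdot e_m|\geq p^{-3p^2}|v|$ for some $0\leq m<p^3$.
\end{lemma}
\begin{proof}
Suppose first that $v\cdot e_m=0$ for all $m<p^3$. The series $\sum_m(v\cdot e_m)t^m$ is a linear combination of logarithmic derivatives of modular units, so it is a modular form of weight $2$ on $\Gamma(p)$. A nonzero such form vanishes to order at most $p(p^2-1)/12$ at a cusp, so this one is zero.

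Take $\kappa\in\FF_{p^2}^\times$. There is an $A\in\SL_2(\FF_p)$ such that $aA$ and $a\kappa$ have the same first coordinate $r(a\kappa)$ for all $a$. By (\ref{E:theta}), the translate of our form by $A$ has constant term
\[
\sum_{a\neq0}v_{Q(a)}\,\beta(r(a\kappa))=\sum_{c\in\Delta}v_{c/Q(\kappa)}\,\nu_c.
\]
This vanishes for every $\kappa$, so $v_\chi\nu_{\bar\chi}=0$ for every $\chi$. Lemma~\ref{L:nu} and $v\cdot\one=0$ now give $v=0$.

We can therefore form an invertible matrix $T$ whose rows are $\one$ and $n-1$ of the vectors $e_m$ with $m<p^3$. Its entries lie in $\OO_F$, and each of its Galois conjugates has norm at most $p^{11}$ by (\ref{E:sizes}). Since $\det T$ is a nonzero algebraic integer, $|\det T|\geq p^{-11n(n-1)}$. So $\|T^{-1}\|\leq p^{11n^2}$. For any $v$ as in the lemma, some coordinate of $Tv$ is then at least $p^{-11n^2-1}|v|\geq p^{-3p^2}|v|$ in absolute value.
\end{proof}

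\section{A bound for special numbers}\label{S:height}

A large special number gives about $n$ small linear forms in the $n$ logarithms $\ell_c$. Applying Baker's method to one of them loses a factor exponential in $n$. We instead eliminate all but three of the logarithms. This makes the coefficients very large, but only their logarithm matters.

\begin{prop}\label{P:height}
Every special number is at most $Y:=2^{40}p^8$.
\end{prop}
\begin{proof}
Let $y\geq p^2$ be special and write $\alpha=\alpha(y)$ and $x=x(y)$. Define the matrix $A=(\alpha_{c^{-1}b})_{c,b}$, so that $A\ell=L\alpha=x$. The characters $\chi$ are orthogonal eigenvectors of $A$ with eigenvalues $\alpha_\chi$, and $x_\chi=\alpha_{\bar\chi}\ell_\chi$. For nontrivial $\chi$, Lemma~\ref{L:nu}, (\ref{E:sizes}) and (\ref{E:x bounds}) give $|x_\chi|\geq yp^3/10$. Hence $|\alpha_\chi|\geq yp/10>24p$.

We also have $\gamma=C\ell$, where the $(c,b)$ entry of $C$ is $12p$ if $b^2=c$ and is $0$ otherwise. Since $\|C\|\leq24p$, the integer matrix $Z=2h(A-C)$ is injective on $\one^\perp$. So it has rank at least $n-1$. By (\ref{E:x bounds}), we have $|Z\ell+2hy\nu|\leq Rp^4e^{-y}$.

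Choose $c_0$ with $\nu_{c_0}\neq0$ and let $Z_c$ be the rows of $Z$. The vectors $\nu_{c_0}Z_c-\nu_cZ_{c_0}$ span a space of dimension at least $n-2$. Let $Z'$ be a matrix whose rows are $n-2$ independent ones. Set $W=6p^{2p+10}y$. Since $|\alpha|\leq2Rp^6y$, the entries of $Z'$ are at most $W$ in absolute value. Those of $Z'\ell$ are at most $We^{-y}$.

Multiply $Z'$ on the left by the adjugate of an invertible $(n-2)\times(n-2)$ submatrix. The first row of the product is nonzero and has at most three nonzero entries. With $B=(p^{3p}y)^n\geq(nW)^n$, we obtain distinct $c_1,c_2,c_3$ and integers $m_i$, not all zero, such that
\[
|m_i|\leq B\qquad\text{and}\qquad|\Lambda|\leq Be^{-y},\qquad\text{where }\Lambda=m_1\ell_{c_1}+m_2\ell_{c_2}+m_3\ell_{c_3}.
\]
We have $\Lambda\neq0$, since the $\pi_c$ are multiplicatively independent.

We now use Matveev's theorem \cite[Corollary~2.3]{Mat}. It concerns a nonzero linear form $\Lambda$, with integer coefficients bounded by $B$, in logarithms of $k$ elements of a field of degree $D$. Let $A_i$ be at least $0.16$, at least the absolute value of the $i$-th logarithm, and at least $D$ times the height of the $i$-th element. Then
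\[
\log|\Lambda|>-2^{6k+20}D^2A_1\cdots A_k\log(eD)\log(eB).
\]
The $\pi_c$ have height at most $\log4$, so we may take $k=3$, $D=n$ and $A_i=p$. This gives
\[
y\leq2^{38}p^5(\log p)\,(2p^2\log p+p\log y).
\]
Since $\log Y\leq16\log p$ and $(\log p)^2\leq p/2$, this inequality fails for $y=Y$. It therefore fails for all $y\geq Y$.
\end{proof}

\section{Existence of a linear relation}\label{S:relation}

Fix $\varepsilon$, $\eta$ and a rational number $y_0\in[5/p,Y]$ whose denominator divides $p^{51}$. Let $I_0$ be the interval $|y-y_0|\leq p^{-51}$. On the disc $|y-y_0|\leq1/p$, we have $|\alpha(y)|\leq Rp^6(Y+2)\leq R^2$ by (\ref{E:x bounds}). So by Cauchy's inequality,
\begin{equation}\label{E:Taylor}
\alpha(y_0+z/p)=\sum_{i\geq0}a_iz^i\qquad\text{with }a_i\in\RR^n\text{ and }|a_i|\leq R^2.
\end{equation}
The series defining $x$ converges on this disc like a geometric series with ratio $e^{-4/p}$, and $\|L^{-1}\|\leq R$. Hence $a_i$ can be computed to $b$ digits in time polynomial in $p$, $i$ and $b$.

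\begin{prop}\label{P:relation}
In time $p^{O(1)}$, one can compute a vector $w\in\ZZ^n$, not a multiple of $\one$, such that $|w|\leq R^6$ and such that $w\cdot\alpha(y)=0$ for every special $y\in I_0$.
\end{prop}
\begin{proof}
Set $k=\lfloor n/2\rfloor$, so $k\geq p/5$. For $i<k$, compute $a_i'\in\QQ^n$ with $|a_i'-a_i|\leq R^{-8}$. Consider the lattice of rank $n$ formed by the vectors
\[
\big(w,\ R^8a_0'\cdot w,\ \ldots,\ R^8a_{k-1}'\cdot w\big)\qquad\text{with }w\in\ZZ^n.
\]

For $w\in\{0,\ldots,R^5\}^n$, each $a_i'\cdot w$ lies in $[-nR^7,nR^7]$. Cut this interval into $R^{10}$ equal parts. Since $(R^5+1)^n>R^{10k}$, there are two such vectors $w$ that give the same part for every $i$. Their difference has entries at most $R^5$ in absolute value, and its products with the $a_i'$ are at most $2nR^{-3}$. So the lattice has a nonzero vector of length at most $2n^2R^5$.

The LLL algorithm therefore finds a nonzero vector of length at most $2^{(n+1)/2}n^2R^5\leq R^6$. The corresponding $w$ is nonzero and satisfies $|w|\leq R^6$ and $|a_i'\cdot w|\leq R^{-2}$. Hence $|a_i\cdot w|\leq2R^{-2}$ for $i<k$.

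For $y\in I_0$, we have $|z|\leq p^{-50}$ in (\ref{E:Taylor}), and so
\[
|w\cdot\alpha(y)|\leq4R^{-2}+2R^8p^{-50k}\leq6R^{-2}<\frac1{2h}.
\]
If $y$ is special, then $2h\,w\cdot\alpha(y)$ is an integer and must be $0$. The same inequality and (\ref{E:sum alpha}) show that $w$ is not a multiple of $\one$.
\end{proof}

To locate the zeros of $w\cdot\alpha$, we need to know that it cannot stay very small on an interval. Define
\[
\lambda:=3^{-3pY},\qquad K:=p^5,\qquad\delta:=\lambda^{3K}.
\]
Note that $\log(1/\delta)=O(p^{14})$.

\begin{lemma}\label{L:small values}
Let $w$ be as in Proposition~\ref{P:relation} and set $f=w\cdot\alpha$. There is no interval $I\subseteq I_0$ of length $\lambda$ on which $|f|\leq\delta$.
\end{lemma}
\begin{proof}
Let $v$ be the orthogonal projection of $L^{-1}w$ to $\one^\perp$. The matrix $L$ preserves $\RR\one$ and $\one^\perp$, and the projection of $w$ has length at least $1/2$. So $(2p^2)^{-1}\leq|v|\leq R^7$. By (\ref{E:sum alpha}),
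\[
f'(y)=-g(\eta e^{-y}),\qquad\text{where }g(t)=\sum_{m\geq0}(v\cdot e_m)t^m.
\]
Set $\rho=e^{-1/p}$, so $1-\rho\geq1/(2p)$. By (\ref{E:sizes}), we have $|g|\leq R^8$ on the disc $|t|\leq\rho$. By Lemma~\ref{L:independence} and Cauchy's inequality,
\begin{equation}\label{E:g lower}
\max_{|t|=1/3}|g(t)|\geq3^{-p^3}p^{-3p^2}(2p^2)^{-1}\geq e^{-2p^3}.
\end{equation}

Suppose that $I$ exists. Cut it into $2K$ equal parts and apply the mean value theorem on every second part. We get $K$ points $y_i$, at distance at least $\lambda/(2K)$ from each other, with $|f'(y_i)|\leq4K\delta/\lambda$. The numbers $t_i=\eta e^{-y_i}$ satisfy $|t_i|\leq\rho^2$, and their distances are at least $e^{-Y-1}\lambda/(2K)\geq2\lambda^2$.

Let $\Pi$ be the polynomial of degree less than $K$ that agrees with $g$ at the $t_i$. By Lagrange's formula, on the unit disc we have
\[
|\Pi|\leq K\cdot\frac{4K\delta}\lambda\cdot\lambda^{-2(K-1)}\leq\lambda^K\leq e^{-5p^3}.
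\]
The function $(g-\Pi)(\rho z)$ is bounded by $2R^8$ on the unit disc and has $K$ zeros of absolute value at most $\rho$. For $|z|\leq1/2$, the Blaschke factor of such a zero has absolute value at most
\[
\frac{1/2+\rho}{1+\rho/2}\leq1-\frac{1-\rho}3\leq e^{-1/(6p)}.
\]
Divide by these factors and apply the maximum principle. For $|t|=1/3$, we obtain $|g(t)-\Pi(t)|\leq2R^8e^{-p^4/6}\leq e^{-5p^3}$. So $|g(t)|\leq2e^{-5p^3}$ on this circle, which contradicts (\ref{E:g lower}).
\end{proof}

\section{Proof of Theorem~\ref{T:ns}}\label{S:final}

The finitely many primes $7\leq p\leq37$ can be handled with the effective bound of \cite{BS} and Lemma~\ref{L:test}. So let $p\geq41$.

Consider all triples $(\varepsilon,\eta,y_0)$ in which $\varepsilon\in\FF_p$ is a non-square, $\eta=\pm1$, and $y_0\in p^{-51}\ZZ\cap[5/p,Y]$. There are $O(p^{60})$ of them, and the intervals $I_0$ cover $[5/p,Y]$. For each triple, we do the following.

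\begin{enumerate}
\item
Compute $w$ by Proposition~\ref{P:relation} and set $f=w\cdot\alpha$.

\item
Truncate (\ref{E:Taylor}) and approximate its coefficients to get a polynomial $\varphi\in\QQ[y]$ with $|f-\varphi|\leq\delta/2$ on $I_0$. Its degree and the number of digits in its coefficients are $p^{O(1)}$.

\item
Compute rational approximations, with error at most $\lambda$, to the roots in $I_0$ of $\varphi-\delta/2$ and $\varphi+\delta/2$. Neither polynomial is zero, by Lemma~\ref{L:small values}. Add the two endpoints of $I_0$ to this list.

\item
For each $y'$ in the list, compute $J(\eta e^{-py'})$ with error at most $1/4$ and record the nearest integer.
\end{enumerate}
Finally, record the integers in $[0,1728]$. Apply Lemma~\ref{L:test} to all recorded integers and output those that pass. Each step takes time $p^{O(1)}$.

It remains to show that no point is missed. Take $P\in\Xns(p)(\QQ)$ with $j(P)$ an integer outside $[0,1728]$. By Propositions~\ref{P:special} and \ref{P:height}, we have $j(P)=J(\eta e^{-py})$ for one of our triples and a special $y\in I_0$. Proposition~\ref{P:relation} gives $f(y)=0$. So $y$ lies in the closed subset of $I_0$ defined by $|\varphi|\leq\delta/2$.

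On this subset $|f|\leq\delta$. By Lemma~\ref{L:small values}, the connected component containing $y$ has length less than $\lambda$. Each endpoint of the component is an endpoint of $I_0$ or a root of $\varphi\pm\delta/2$. So the list in step (iii) contains a number $y'$ with $|y-y'|\leq2\lambda$.

On $[4/p,Y+1]$, the derivative of $J(\eta e^{-py})$ with respect to $y$ is at most $e^{2pY}$ in absolute value. Therefore
\[
|J(\eta e^{-py'})-j(P)|\leq2\lambda e^{2pY}<1/4,
\]
and step (iv) records $j(P)$. \qed

\end{document}
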